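\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\Mov}{\overline{\mathrm{Mov}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title[Complete curves in open varieties]
{Complete curves in open varieties and pseudoconcavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over the algebraic closure of a finite field, we prove that a quasi-projective variety whose line bundles have finite-dimensional spaces of sections contains a complete curve through any finite set of points. We deduce that exceptional divisors are avoided by curves in every dimension, and obtain a Fekete--Szeg\H{o} theorem for affine varieties over global function fields.
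\end{abstract}
\maketitle

\section*{Introduction}

Let $\F$ be the algebraic closure of a finite field of characteristic $p$. Unless another field is specified, a \textit{variety} is an integral quasi-projective scheme of positive dimension over $\F$, and a \textit{curve} is a variety of dimension one. A variety $U$ will be called \textit{pseudoconcave} if $H^0(U,\cL)$ is finite-dimensional for every line bundle $\cL$ on $U$. We are concerned with the problem of finding complete curves in varieties that are not themselves complete.

The usual method is to compactify $U$ with a boundary of codimension $\geq 2$, and to take linear sections. For surfaces, Artin's contraction theorem \cite{Artin} provides such a compactification when the boundary is negative definite. In higher dimension, Keel's criterion \cite{Keel} contracts the boundary in favourable cases. But nef and big line bundles over $\F$ need not be semiample \cite{Totaro}, and there are smooth pseudoconcave threefolds with no small compactification at all (Remark \ref{nocontraction}).

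The problem also arises in arithmetic. If $U$ is fibered over a projective curve, the horizontal complete curves in $U$ are the algebraic points of the generic fiber that are integral at all places. Moret-Bailly's theorem \cite{MB} produces integral points only if one place is left free. When all places are constrained, the case of one-dimensional fibers is governed by Rumely's generalization \cite{Rumely} of the theorem of Fekete and Szeg\H{o} \cite{FS}. For fibers of higher dimension, Chinburg's sectional capacity \cite{Chinburg, RLV} gives a necessary condition for the density of such points. Chinburg, Moret-Bailly, Pappas and Taylor gave a sufficient condition, and raised the problem of closing the gap between the two \cite[Theorem 1.3, Question 1.6]{CMPT}.

Our main result is an existence theorem valid in all dimensions.

\begin{thm}\label{main}
Every finite set of closed points of a pseudoconcave variety $U$ is contained in a complete curve $C\subset U$.
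\end{thm}

No assumption is made on the singularities of $U$ or on its boundary. The hypothesis on the base field is optimal: over any other algebraically closed field, there are pseudoconcave surfaces without complete curves (Remark \ref{otherfields}). The curves that we construct acquire an ample normal bundle in a variety that is proper over $U$, and this property characterizes pseudoconcavity (Proposition \ref{converse}).

Theorem \ref{main} has a numerical counterpart. If $X$ is a smooth projective variety, let $\Mov(X)\subset N^1(X)_{\R}$ be the closed convex cone generated by the line bundles whose base locus has codimension $\geq 2$. Following Boucksom \cite{Boucksom}, a reduced divisor $D\subset X$ is \textit{exceptional} if no non-zero effective $\R$-divisor supported on $D$ has its class in $\Mov(X)$. On a surface, this means that $D$ is negative definite.

\begin{thm}\label{main2}
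Let $X$ be a smooth projective variety of dimension $\geq 2$.
\begin{enumerate}[(i)]
\item If $D\subset X$ is exceptional, every finite set of closed points of $X\setminus D$ is contained in a complete curve disjoint from $D$.
\item Let $\alpha\in N_1(X)_{\Q}$ be non-negative on effective divisors and positive on $\Mov(X)\setminus\{0\}$. Then only finitely many prime divisors have degree $0$ on $\alpha$. Every finite set of closed points in their complement is contained in a complete curve whose class is a positive multiple of $\alpha$.
\end{enumerate}
\end{thm}

By \cite{BDPP}, and \cite{FL} in positive characteristic, a class that is non-negative on effective divisors is a limit of positive combinations of classes of moving curves. Over $\mathbb{C}$, Wu \cite{Wu} has refined this using smooth curves with ample normal bundle. These approximation results do not yield curves on the boundary of the movable cone of curves. Theorem \ref{main2} (ii) reaches all the rational boundary classes that are orthogonal to no movable divisor class. This part of the boundary has been studied by Lehmann and Xiao \cite{LX}.

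To state our arithmetic application, let $K$ be a global function field of characteristic $p$. We normalize its absolute values $|\cdot|_v$ so that the product formula holds, and extend them to algebraic closures $\bar{K}_v$ of the completions. Let $V\subset\mathbb{A}^d_K$ be a geometrically integral closed subscheme. Choose radii $r_{v,i}\in p^{\Q}$ for $1\leq i\leq d$, equal to $1$ for almost all $v$, and set
$$E_v:=\{x\in V(\bar{K}_v)\ :\ |x_i|_v\leq r_{v,i}\textrm{ for all }i\}.$$
For $f\in K[V]$, let $\|f\|_v$ be the supremum of $|f|_v$ on $E_v$ (it is $0$ if $E_v$ is empty). Fix a place $w$. For $\rho>1$, define $E_w(\rho)$ by multiplying the radii $r_{w,i}$ by $\rho$, and set $E_v(\rho):=E_v$ for $v\neq w$. Let $V(\rho)$ be the set of $x\in V(\bar{K})$ all of whose conjugates lie in $E_v(\rho)$, for every $v$.

\begin{thm}\label{main3}
The following conditions are equivalent:
\begin{enumerate}[(i)]
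\item $V(\rho)$ is Zariski dense in $V$ for every $\rho>1$,
\item $\prod_v\|f\|_v\geq 1$ for every non-zero $f\in K[V]$.
\end{enumerate}
\end{thm}

For these adelic sets, the product formula is thus the only obstruction to density, in any dimension. Our criterion does not go through the finite morphism capacity of \cite{CMPT}, and we do not compare that invariant with the sectional capacity. We do not treat number fields.

\vspace{1em}

In section \ref{section1}, we show that a divisor is avoided by curves as soon as two suitable polarizations give it different degrees (Proposition \ref{criterion}). This is the only step that requires the base field to be algebraic over $\F_p$. We then derive the three theorems, granting the existence of the polarizations.

They are constructed on an alteration in section \ref{section2}. The difficulty is that the section ring of $U$ need not be finitely generated: each time a linear system is resolved, new boundary divisors appear, and all of them must be avoided. We use Frobenius to bound the poles of all sections in terms of a single linear system. This implies that sections cannot vanish much on the boundary, and makes it possible to move the polarization by a variational argument.

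\section{Constructing complete curves}\label{section1}

\subsection{Pseudoconcave varieties}

An \textit{alteration} is a proper, surjective and generically finite morphism of varieties. By de Jong \cite[Theorem 4.1]{deJong}, every projective variety has an alteration that is smooth and projective. The next lemma allows us to use this theorem freely.

\begin{lem}\label{stability}
Let $f:U'\to U$ be a proper surjective morphism of varieties. If $U$ is pseudoconcave, so is $U'$.
\end{lem}

\begin{proof}
If $\cL$ is a line bundle on $U'$, the sheaf $\mathcal{F}:=f_*\cL$ is coherent and torsion-free. Choose a line bundle $\cM$ on $U$ such that $\mathcal{F}^{\vee}\otimes\cM$ is generated by finitely many global sections. Dualizing yields injections $\mathcal{F}\subset\mathcal{F}^{\vee\vee}\subset\cM^{\oplus r}$. Hence $H^0(U',\cL)=H^0(U,\mathcal{F})$ is finite-dimensional.
\end{proof}

Let us relate pseudoconcavity to exceptional divisors.

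\begin{lem}\label{movable}
Let $X$ be a smooth projective variety. For $k\geq 1$, let $P_k$ and $Q_k$ be effective $\Q$-divisors with no common component. If the classes of the $P_k$ and of the $Q_k$ converge to the same class $\xi$, then $\xi\in\Mov(X)$.
\end{lem}

\begin{proof}
Let $G$ be a $\Q$-divisor such that $G-\xi$ is ample. For $k\gg 0$, both $G-P_k$ and $G-Q_k$ are ample. The stable base locus of $G$ is then contained in the intersection of the supports of $P_k$ and $Q_k$, so that $G\in\Mov(X)$. Now let $G$ tend to $\xi$.
\end{proof}

\begin{lem}\label{exceptional}
The complement $U$ of an exceptional divisor $D$ in a smooth projective variety $X$ is pseudoconcave.
\end{lem}

\begin{proof}
Every line bundle on $U$ is the restriction of some $\cO_X(L)$. Suppose that $H^0(U,L)$ is infinite-dimensional. The poles of its elements along $D$ are then unbounded. We may thus write $L\sim Y_k-Z_k$, where $Y_k$ and $Z_k$ are effective with no common component, $Z_k$ is supported on $D$, and the sum $z_k$ of the coefficients of $Z_k$ tends to infinity. Along a subsequence, $Z_k/z_k$ converges to a non-zero effective $\R$-divisor supported on $D$. Its class is also the limit of the classes of the $Y_k/z_k$. By Lemma \ref{movable}, $D$ is not exceptional.
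\end{proof}

\subsection{A numerical criterion}

We will rely on Artin's theorem \cite[Theorem 2.9]{Artin}. Its proof uses that numerically trivial line bundles on one-dimensional projective schemes over $\F$ are torsion.

\begin{thm}[Artin]\label{Artin}
Let $C_1,\dots,C_r$ be distinct complete curves on a smooth projective surface $S$ over $\F$, with negative definite intersection matrix. Then there is a birational morphism $S\to\bar{S}$ to a normal projective surface that maps $\bigcup_i C_i$ to a finite set, and is an isomorphism between their complements.
\end{thm}

\begin{prop}\label{criterion}
Let $X$ be a smooth projective variety of dimension $n\geq 2$, let $D_1,\dots,D_r$ be distinct prime divisors, and let $U$ be their complement. Suppose that there are ample divisors $N$ and $B$ such that $N-B$ is linearly equivalent to an effective divisor, and
\begin{equation}\label{twodegrees}
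N^{n-1}\cdot D_i<B^{n-1}\cdot D_i\quad\textrm{for }1\leq i\leq r.
\end{equation}
Then there exist a $\mathbb{P}^1$-bundle $\pi:P\to X$ and a smooth complete curve $C\subset\pi^{-1}(U)$ with ample normal bundle, such that $\pi(C)$ meets every prime divisor of $X$ that is contained in $U$.
\end{prop}

\begin{proof}
Let $\pi:P\to X$ be the bundle of rank one quotients of $\cO_X(N)\oplus\cO_X(B)$. Its tautological class $\xi$ is ample, and the relation $(\xi-\pi^*N)(\xi-\pi^*B)=0$ gives
$$\beta:=\pi_*(\xi^{n-1})=\sum_{a+b=n-2}N^aB^b.$$
Choose $l$ such that $l\xi$ is very ample, and let $S\subset P$ be the intersection of $n-1$ general members of $|l\xi|$. By Bertini's theorems \cite[Corollaire 6.11]{Jouanolou}, $S$ is a smooth connected surface and the $C_i:=S\cap\pi^{-1}(D_i)$ are distinct integral curves. On $S$, one has $C_i\cdot C_j=l^{n-1}D_i\cdot D_j\cdot\beta$.

We claim that this intersection matrix is negative definite. Write $N-B\sim Y+\sum_j z_jD_j$, where $z_j\geq 0$ and $Y$ is effective and contains no $D_i$. Set $Z:=\sum_j z_jC_j$. As $Y\cdot D_i\cdot\beta\geq 0$, we get from (\ref{twodegrees}):
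$$Z\cdot C_i\leq l^{n-1}(N-B)\cdot\beta\cdot D_i=l^{n-1}(N^{n-1}-B^{n-1})\cdot D_i<0.$$
In particular, every $z_i$ is positive. The claim now follows from the identity
$$\Big(\sum_i x_iz_iC_i\Big)^2=\sum_i x_i^2z_i\,(Z\cdot C_i)-\sum_{i<j}(x_i-x_j)^2z_iz_j\,(C_i\cdot C_j),$$
valid for all real numbers $x_i$.

Let $S\to\bar{S}$ be the contraction given by Theorem \ref{Artin}. A general hyperplane section of $\bar{S}$ is smooth and connected, and avoids the images of the $C_i$. It may be viewed as a complete curve $C\subset S\cap\pi^{-1}(U)$. Its normal bundle in $P$ is an extension of $\cO_C(l\xi)^{\oplus (n-1)}$ by $\cO_S(C)|_C$, hence is ample. Finally, let $\Gamma\subset U$ be a prime divisor of $X$. Then $S\cap\pi^{-1}(\Gamma)$ contains a complete curve. This curve is disjoint from the $C_i$. It is therefore not contracted in $\bar{S}$, and it meets $C$.
\end{proof}

\subsection{Curves through finite sets}

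In section \ref{section2}, we show that the hypotheses of Proposition \ref{criterion} hold on an alteration if $U$ is pseudoconcave. This is all that is needed for the:

\begin{proof}[Proof of Theorem \ref{main}]
A pseudoconcave curve is not affine, hence is complete. We may thus suppose that $\dim(U)\geq 2$, and that the given set $\Sigma$ has at least two elements. Take a projective compactification of $U$, blow up its boundary and the points of $\Sigma$, and let $X$ be a smooth projective alteration of the result. The preimage of $U$ in $X$ is the complement of a divisor, and it is pseudoconcave by Lemma \ref{stability}. By Proposition \ref{polarizations}, we may replace $X$ by a further alteration so that Proposition \ref{criterion} applies to this open subset. Let $C$ be the curve that it provides.

For each $x\in\Sigma$, some prime divisor of $X$ is mapped to $x$, and $\pi(C)$ meets it. The image of $C$ in $U$ is therefore complete, irreducible and contains $\Sigma$. As it is not a point, it is a curve.
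\end{proof}

The construction has a converse.

\begin{prop}\label{converse}
A variety $U$ of dimension $\geq 2$ is pseudoconcave if and only if there is a proper surjective morphism $W\to U$, where $W$ is a smooth variety containing a smooth complete curve $C$ with ample normal bundle.
\end{prop}

\begin{proof}
The direct implication has just been proved. Conversely, let $\mathcal{N}$ be the normal bundle of $C$, and let $\cL$ be a line bundle on $U$. Filter $H^0(U,\cL)\subset H^0(W,\cL|_W)$ by the order of vanishing along $C$. The filtration is separated, and its graded pieces embed in the spaces $H^0(C,\cL|_C\otimes\Sym^j\mathcal{N}^{\vee})$. It suffices to show that these vanish for $j\gg 0$. Fix $x\in C$. Ample bundles on curves are $p$-ample \cite[Proposition 7.3]{Ample}, so some Frobenius pull-back $F^{e*}\mathcal{N}$ is a quotient of a direct sum of copies of $\cO_C(x)$. Then $F^{e*}(\cL|_C\otimes\Sym^j\mathcal{N}^{\vee})$ embeds in a direct sum of copies of $\cL^{\otimes p^e}|_C(-jx)$, which has negative degree for $j\gg 0$.
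\end{proof}

\begin{rem}\label{otherfields}
The following variant of an example of Hironaka \cite[V, Example 5.7.3]{Hartshorne} shows that Theorem \ref{main} fails over every algebraically closed field that is not algebraic over a finite field. Choose a smooth plane cubic, with a flex as origin, that has a point $x$ of infinite order. Blow up $x,2x,\dots,10x$, and let $U$ be the complement of the strict transform of the cubic. This curve has self-intersection $-1$, so $U$ is pseudoconcave. A complete curve in $U$ would cut on the cubic a non-zero effective divisor supported on the ten points, with sum zero. This is impossible.
\end{rem}

\begin{rem}\label{nocontraction}
Theorem \ref{main} cannot be proved by compactifying $U$ with a small boundary. Let $A$ be a simple abelian surface over $\F$. It has Picard number $2$, and its non-zero effective divisors are ample. Let $U\to A$ be the $\mathbb{G}_m$-torsor associated with a divisor $L$ such that $L^2<0$. Every line bundle on $U$ comes from a divisor $M$ on $A$, and its space of sections $\bigoplus_{j\in\Z}H^0(A,M+jL)$ is finite-dimensional.

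Suppose that $U$ is the complement of a subset of codimension $\geq 2$ in a normal projective variety, and let $M$ correspond to an ample line bundle on that variety. The ring $\bigoplus_{k\geq 0,\,j\in\Z}H^0(A,kM+jL)$ is then finitely generated of dimension $4$. This forces $M$ and $L$ to be numerically independent. The classes $kM+jL$ of the non-zero pieces, other than $0$, then span the ample cone of $A$. As this cone is open, the ring cannot be finitely generated.
\end{rem}

\subsection{The boundary of the movable cone}

To prescribe the numerical class of a curve, we apply Theorem \ref{main} to a torsor under a torus.

\begin{proof}[Proof of Theorem \ref{main2}]
Statement (i) follows from Lemma \ref{exceptional} and Theorem \ref{main}.

To prove (ii), we measure degrees of divisors with a fixed polarization. Suppose that there are distinct prime divisors $\Gamma_k$ such that $\alpha\cdot\Gamma_k/\deg(\Gamma_k)$ tends to $0$. Along a subsequence, the classes of the $\Gamma_k/\deg(\Gamma_k)$ converge to a non-zero class $\xi$. Lemma \ref{movable}, applied to consecutive terms, shows that $\xi\in\Mov(X)$. This is absurd because $\alpha\cdot\xi=0$. Hence only finitely many prime divisors $D_1,\dots,D_r$ have degree $0$ on $\alpha$, and there is $\varepsilon>0$ such that
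\begin{equation}\label{gap}
\alpha\cdot\Gamma\geq\varepsilon\deg(\Gamma)\quad\textrm{for every other prime divisor }\Gamma.
\end{equation}
The hypothesis on $\alpha$ implies that $\bigcup_iD_i$ is exceptional. Its complement $U$ is pseudoconcave by Lemma \ref{exceptional}.

Let $\alpha^{\perp}\subset N^1(X)_{\Q}$ be the orthogonal of $\alpha$. Choose divisors $L_1,\dots,L_s$ whose classes lie in $\alpha^{\perp}$ and form a basis of $\alpha^{\perp}/\langle D_1,\dots,D_r\rangle$. Let $W\to U$ be the associated $\mathbb{G}_m^s$-torsor. We claim that $W$ is pseudoconcave. A line bundle on $W$ is the pull-back of a divisor $M$ on $X$, and its space of sections is
$$\bigoplus_{a\in\Z^s}H^0\Big(U,M+\sum_ja_jL_j\Big).$$
Each term is finite-dimensional. If the term of index $a$ is non-zero, one may write $M+\sum_ja_jL_j\sim Y+\sum_it_iD_i$, where $t_i\in\Z$ and $Y$ is effective and contains no $D_i$. Then $\alpha\cdot Y=\alpha\cdot M$, so (\ref{gap}) bounds the degree of $Y$. This leaves finitely many possibilities for the numerical class of $Y$, hence for $a$. The claim is proved.

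Enlarge the given set so that it has at least two points, and lift it to $W$. Theorem \ref{main} provides a complete curve in $W$ through the lifts. Its image $C\subset U$ is a complete curve on which the $D_i$ and the $L_j$ have degree $0$. The class of $C$ thus vanishes on $\alpha^{\perp}$, and is proportional to $\alpha$. The ratio is positive since both classes are positive on ample divisors.
\end{proof}

\subsection{Integral points}

\begin{proof}[Proof of Theorem \ref{main3}]
That (i) implies (ii) is Fekete's classical argument. Suppose that $f\neq 0$ and $\prod_v\|f\|_v<1$. As $\rho\in p^{\Q}$ decreases to $1$, the supremum of $|f|_w$ on $E_w(\rho)$ tends to $\|f\|_w$. Indeed, these suprema may be computed on the corresponding Berkovich affinoids, which form a decreasing family of compact sets. For $\rho$ close to $1$, the product of the suprema of $|f|_v$ on the $E_v(\rho)$ is thus $<1$. If $x\in V(\rho)$, the product formula for the norm of $f(x)$ shows that $f(x)=0$.

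Assume (ii), and let $\rho>1$. We may suppose that $\rho\in p^{\Q}$. Let $r'_{v,i}$ be the radii defining $E_v(\rho)$. Choose a finite extension $K'\subset\bar{K}$ of $K\F$, and let $T$ be the smooth projective curve over $\F$ with function field $K'$. A closed point $t\in T$ lies above a place $v$, and determines an extension $|\cdot|_t$ of $|\cdot|_v$. If $K'$ is sufficiently ramified at finitely many places, there exist $g_{t,i}\in K'$ with $|g_{t,i}|_t=r'_{v,i}$, and $\rho$ lies in the value group of each point above $w$.

For each $i$, the $g_{t,i}$ are local generators of a line bundle on $T$. The total space of the direct sum of these line bundles has generic fiber $\mathbb{A}^d_{K'}$. Let $U$ be the closure of $V_{K'}$ in it. This variety is affine over $T$, and its ring of functions above $\cO_{T,t}$ is
$$A_t:=\cO_{T,t}[y_1,\dots,y_d]\subset K'[V],\quad\textrm{where }y_i:=x_i/g_{t,i}.$$

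We claim that $U$ is pseudoconcave. Let $\Theta\subset T$ be the reduced divisor above $w$. Its pull-back to $U$ is ample, so every line bundle on $U$ embeds in some $\cO_U(m\Theta)$. Suppose that $H^0(U,\cO_U(m\Theta))$ is infinite-dimensional. For $t\in\Theta$, let $\varpi_t$ be a uniformizer. The ideal $I_t:=(\varpi_t,y_1,\dots,y_d)^{m+1}$ has finite codimension in $A_t$ over $\F$. Consequently, there is a non-zero $f\in K'[V]$ such that $f\in A_t$ for $t\notin\Theta$ and $\varpi_t^mf\in I_t$ for $t\in\Theta$.

Consider a $K$-embedding $K'\to\bar{K}_v$, inducing the point $t$. If $v\neq w$, one has $|f|_v\leq 1$ on $E_v$. If $v=w$, one has $|y_i|_w\leq\rho^{-1}\leq|\varpi_t|_t$ on $E_w$, so that $|f|_w\leq|\varpi_t|_t<1$ on $E_w$. The function $f$ is defined over a finite extension of $K$, and its norm is a non-zero element of $K[V]$ that contradicts (ii). This proves the claim.

Let $V'\subsetneq V$ be closed. Choose two closed points of $U$ outside the closure of $V'_{K'}$, above distinct points of $T$. By Theorem \ref{main}, they lie on a complete curve $C\subset U$, which dominates $T$. Its generic point defines a point $x\in V(\bar{K})$ outside $V'$. Since $C$ is complete, $|y_i(x)|\leq 1$ at every place above $t$, for every $t\in T$. This means that $x\in V(\rho)$.
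\end{proof}

\section{Constructing the polarizations}\label{section2}

In this section, $X$ is a smooth projective variety of dimension $n\geq 2$, and $D\subset X$ is a reduced divisor whose complement $U$ is pseudoconcave. On an alteration of $X$, a prime divisor is a \textit{boundary divisor} if it lies in the preimage of $D$. We denote a Cartier divisor and its pull-backs by the same letter.

It remains to prove the next proposition, which was used in the proof of Theorem~\ref{main}. It will follow in \S\ref{parmax} from Propositions \ref{fewzeros} and \ref{slices}.

\begin{prop}\label{polarizations}
There exist a smooth projective alteration $X'\to X$ and ample divisors $N$ and $B$ on $X'$ such that $N-B$ is linearly equivalent to an effective divisor, and $N^{n-1}\cdot\Gamma<B^{n-1}\cdot\Gamma$ for every boundary divisor $\Gamma\subset X'$.
\end{prop}

\subsection{Frobenius and orders of poles}

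Fix a very ample divisor $H$ on $X$, and set $R_j:=H^0(U,jH)$ for $j\geq 0$. Let $\fa_j$ be the fractional ideal on $X$ generated locally by the functions $s/h^j$, where $s\in R_j$ and $h$ is a local generator of $\cO_X(H)$. It is coherent because $U$ is pseudoconcave. One has $\cO_X\subset\fa_j$, with equality on $U$, and $\fa_i\fa_j\subset\fa_{i+j}$. In particular, the $\fa_j$ increase with $j$.

The following lemma gives an inclusion in the other direction. It is a form of the uniform global generation and subadditivity of asymptotic test ideals (see Musta\c{t}\u{a} \cite{Mustata}). The use of Castelnuovo--Mumford regularity in its proof goes back to Keeler \cite{Keeler} and Hara.

\begin{lem}\label{frobenius}
There is an integer $c\geq 1$ such that $\fa_{qm}\subset\fa_{m+c}^{\,q}$ for every $m\geq 1$ and every large enough power $q=p^e$ of $p$.
\end{lem}

\begin{proof}
Let $F$ be the absolute Frobenius morphism of $X$. It is finite and flat, and duality gives $(F^e_*\cO_X)^{\vee}\simeq F^e_*\omega_X\otimes\omega_X^{-1}$. For $e\gg 0$ and $1\leq i\leq n$, Serre vanishing shows that
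$$H^i\big(X,F^e_*\omega_X\otimes\cO_X((n+1-i)H)\big)=H^i\big(X,\omega_X(q(n+1-i)H)\big)=0.$$
The sheaf $F^e_*\omega_X\otimes\cO_X((n+1)H)$ is thus $0$-regular, hence globally generated. Choose $c\geq 1$ such that $\omega_X^{-1}((c-n-1)H)$ is globally generated. Then $(F^e_*\cO_X)^{\vee}(cH)$ is globally generated for $e\gg 0$. Dualizing and twisting by $\cO_X((m+c)H)$, we get a locally split injection
$$F^e_*\cO_X(qmH)\to\cO_X((m+c)H)^{\oplus r}.$$
It sends $s\in R_{qm}$ to a tuple $(s_1,\dots,s_r)$ of elements of $R_{m+c}$.

Near a point of $X$, choose a basis $(e_i)$ of $F^e_*\cO_X$ and write $s/h^{qm}=\sum_if_i^qe_i$, where the $f_i$ are rational functions. A local splitting expresses the $f_i$ as $\cO_X$-linear combinations of the $s_j/h^{m+c}$. Hence $f_i\in\fa_{m+c}$, and $s/h^{qm}\in\fa_{m+c}^{\,q}$.
\end{proof}

We now fix an integer $m$ so large that
\begin{equation}\label{eta}
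\eta:=1-\Big(\frac{m}{m+c}\Big)^{n-1}<\frac{1}{n}.
\end{equation}
Let $X_1\to X$ be the normalized blow-up of $\fa_{m+c}$. It is an isomorphism above $U$, and $\fa_{m+c}\cO_{X_1}=\cO_{X_1}(E)$ for an effective Cartier divisor $E$ disjoint from $U$. The divisor
$$N:=(m+c)H+E$$
is base-point free and big.

\begin{lem}\label{poles}
For every $j\geq 1$, one has $R_{jm}=H^0(X_1,jmH+jE)$.
\end{lem}

\begin{proof}
Let $f$ be a non-zero local section of $\fa_{jm}$. For $q\gg 0$, Lemma \ref{frobenius} gives $f^{\lfloor q/j\rfloor}\in\fa_{qm}\subset\fa_{m+c}^{\,q}$. Above its domain of definition, we thus have $\lfloor q/j\rfloor\,\mathrm{div}(f)+qE\geq 0$ on $X_1$. Letting $q$ tend to infinity yields $\mathrm{div}(f)+jE\geq 0$. As $X_1$ is normal, this proves one inclusion. The other is obtained by restricting to $U$.
\end{proof}

\subsection{Zeros on the boundary}

The bound on poles forces every divisor in $|dN|$ to lie mostly in $U$.

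\begin{lem}\label{counting}
Let $d\geq 1$, and write a member of $|dN|$ as $Y+Z$, where the components of $Z$ are boundary divisors of $X_1$ and those of $Y$ are not. Then $N^{n-1}\cdot Z\leq\eta\,dN^n$.
\end{lem}

\begin{proof}
Replacing the divisor by a multiple, we may suppose that $a:=d(m+c)/m$ is an integer. Its equation restricts on $U$ to a section $\sigma\in R_{am}$. Let $\mathcal{Y}\subset X_1$ be the scheme-theoretic closure of the zero scheme of $\sigma$ in $U$. The cycle associated with $\mathcal{Y}$ is $Y$.

Let $i\geq 1$. By Lemma \ref{poles}, the elements of $R_{iam}$ may be restricted to $\mathcal{Y}$. Those that vanish on $\mathcal{Y}$ are divisible by $\sigma$ on $U$. It follows that
$$\dim R_{iam}-\dim R_{(i-1)am}\leq h^0(\mathcal{Y},ia(mH+E))\leq h^0(\mathcal{Y},iaN).$$
For the second inequality, multiply by a section of $iacH$ that vanishes at no associated point of $\mathcal{Y}$. Since $N$ is nef, asymptotic Riemann--Roch \cite[VI.2.15]{Kollar} shows that $h^0(\mathcal{Y},iaN)=(N^{n-1}\cdot Y)(ia)^{n-1}/(n-1)!+O(i^{n-2})$. Summing over $1\leq i\leq k$, we get
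$$\dim R_{kam}\leq(N^{n-1}\cdot Y)\,a^{n-1}\frac{k^n}{n!}+O(k^{n-1}).$$
On the other hand, $R_{kam}=R_{kd(m+c)}$ contains $H^0(X_1,kdN)$, whose dimension is $N^nd^nk^n/n!+O(k^{n-1})$. Therefore
$$N^{n-1}\cdot Y\geq(d/a)^{n-1}dN^n=(1-\eta)\,dN^n.$$
We conclude using $N^{n-1}\cdot(Y+Z)=dN^n$.
\end{proof}

Let $\varphi:X_2\to X_1$ be a smooth projective alteration, and let $D_1,\dots,D_r$ be the boundary divisors of $X_2$.

\begin{prop}\label{fewzeros}
Let $Z=\sum_iz_iD_i$ be an effective $\R$-divisor such that $N-Z$ is pseudo-effective. Then $N^{n-1}\cdot Z\leq\eta N^n$, the intersection numbers being computed on $X_2$.
\end{prop}

\begin{proof}
As $N$ is big, so is $N-\theta Z$ for $0\leq\theta<1$. By approximation, we may therefore suppose that $Z$ has rational coefficients and that $N-Z$ is big. Then $dN\sim dZ+G$ for some $d\geq 1$ such that $dZ$ is integral, and some effective divisor $G$. Pushing forward, we obtain a member $d\varphi_*Z+\varphi_*G$ of the linear system $|d\deg(\varphi)N|$ on $X_1$. Its boundary part is at least $d\varphi_*Z$. Lemma \ref{counting} and the projection formula give the result.
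\end{proof}

\subsection{Slices of Okounkov bodies}

We denote by $\vol(L)$ the volume of an $\R$-divisor $L$. It is a continuous function of the numerical class of $L$, and is positive exactly when $L$ is big (see \cite[\S 4]{LM} for arbitrary characteristic). Euclidean volumes are denoted by $\Vol$.

The next proposition converts a decrease of the volume in the direction of a divisor into a degree along its strict transform. We follow the method by which Lazarsfeld and Musta\c{t}\u{a} differentiate the volume \cite[\S 4]{LM}. We give the details because no hypothesis on base loci is available to us.

\begin{prop}\label{slices}
Let $L$ be a big $\R$-divisor on $X_2$, and let $w_1,\dots,w_r\geq 0$ and $\delta>0$. Suppose that
\begin{equation}\label{decrease}
\vol(L)-\vol(L-tD_i)\geq nt(w_i+2\delta)
\end{equation}
for all $i$ and all small $t>0$. Then there exist a birational morphism $X_3\to X_2$ from a normal projective variety and a semiample $\Q$-Cartier $\Q$-divisor $B$ on $X_3$ such that $L-B$ is big, and $B^{n-1}\cdot D'_i>w_i$ for all $i$, where $D'_i$ is the strict transform of $D_i$.
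\end{prop}

\begin{proof}
We make four successive choices. Let $\theta\in(0,1)$ be a rational number such that $\theta^{n-1}(w_i+\delta)>w_i$ for all $i$. Let $A$ be an ample $\Q$-divisor such that $L-\theta(L+A)$ is big. Let $t>0$ be a rational number such that, for all $i$, (\ref{decrease}) holds, $A+tD_i$ is ample and $L-tD_i$ is big. Finally, let $L_0$ be a $\Q$-divisor so close to $L$ that $L-\theta(L_0+A)$, $L_0$ and the $L_0-tD_i$ are big, and that
\begin{equation}\label{decrease2}
\vol(L_0)-\vol(L_0-tD_i)>nt(w_i+\delta)\quad\textrm{for all }i.
\end{equation}

Fix $i$. At a smooth closed point of $D_i$, choose local coordinates $y_1,\dots,y_n$ on $X_2$ such that $y_1$ is an equation of $D_i$. For a non-zero section $s$ of a line bundle, let $\nu(s)\in\Z^n$ be the lexicographically smallest exponent in the expansion of $s$. Its first coordinate is the order of $s$ along $D_i$. In the same way, $y_2,\dots,y_n$ define a surjective valuation $\nu':\F(D_i)^*\to\Z^{n-1}$.

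When $kL_0$ is integral, let $\Omega_k$ be the set of values of $\nu$ on $H^0(X_2,kL_0)\setminus\{0\}$. Recall from \cite[\S 1]{LM} that the dimension of a space of sections is the number of values that $\nu$ takes on it, and that $\Omega:=\bigcup_k\frac{1}{k}\Omega_k$ is bounded. Multiplying sections shows that $\Omega$ is stable under convex combinations with rational coefficients. Its closure $\Delta$ is thus compact and convex. One has
$$h^0(kL_0)-h^0(kL_0-ktD_i)=\#\{\gamma\in\Omega_k\ :\ \gamma_1<kt\}$$
for $k$ divisible enough. As $\Omega_k\subset\Z^n\cap k\Delta$, we deduce from (\ref{decrease2}) that
$$\Vol(\Delta\cap\{\gamma_1\leq t\})>t\,\frac{w_i+\delta}{(n-1)!}.$$
This inequality remains true if $\Delta$ is replaced by the convex hull $\Pi$ of a suitable finite subset of $\Omega$. By Fubini's theorem, and since the volume of the slices of a polytope varies continuously in the interior of their range, there is a rational number $u\in(0,t)$ such that the slice $\Pi_u:=\Pi\cap\{\gamma_1=u\}$ satisfies
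\begin{equation}\label{slice}
(n-1)!\,\Vol(\Pi_u)>w_i+\delta.
\end{equation}

The vertices of $\Pi_u$ are rational convex combinations of vertices of $\Pi$, so they belong to $\Omega$. For $k$ divisible enough, the vertices of $k\Pi_u$ are therefore values of $\nu$ on sections of $kL_0$. These sections vanish to order exactly $ku$ along $D_i$, and we view them as sections of $k(L_0-uD_i)$. Since $A+uD_i$ is ample, we may multiply them by one section of $k(A+uD_i)$ that does not vanish identically on $D_i$. We obtain sections $s_0,\dots,s_l$ of $k(L_0+A)$, with non-zero restrictions to $D_i$, such that the convex hull of the $\nu'(s_j/s_0)$ is a translate of $k\Pi_u$.

Choose $k$ that works for all $i$, and such that $|k(L_0+A)|$ is not empty. Let $X_3$ be the normalized blow-up of the base ideal of this linear system. On $X_3$, write $k(L_0+A)=M+G$, where $M$ is base-point free and $G$ is the fixed part. No $D_i$ is contained in the base locus, so the $s_j$ induce non-zero sections of $M$ on $D'_i$ with the same ratios. By Lemma \ref{polytope} below and (\ref{slice}),
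$$M^{n-1}\cdot D'_i>k^{n-1}(w_i+\delta).$$
Set $B:=\frac{\theta}{k}M$. Then $B^{n-1}\cdot D'_i>w_i$, and $L-B=L-\theta(L_0+A)+\frac{\theta}{k}G$ is big.
\end{proof}

The lemma that we have applied is a special case of the results of Kaveh and Khovanskii \cite{KK}. It has a short direct proof.

\begin{lem}\label{polytope}
Let $\cM$ be a globally generated line bundle on a projective variety $W$ of dimension $d$, and let $\nu:\F(W)^*\to\Z^d$ be a surjective valuation. Let $s_0,\dots,s_l$ be non-zero sections of $\cM$, and let $\Pi$ be the convex hull of the $\nu(s_j/s_0)$. Then $\cM^d\geq d!\,\Vol(\Pi)$.
\end{lem}

\begin{proof}
We may suppose that $\Vol(\Pi)>0$. For a non-zero section $s$ of $\cM^{\otimes k}$, set $\nu(s):=\nu(s/s_0^k)$. Sections with distinct values are linearly independent. Triangulate $\Pi$, using only vertices of the form $\nu(s_j)$. For a $d$-simplex $\Lambda$ of the triangulation, the $\binom{k+d}{d}$ monomials of degree $k$ in the sections attached to its vertices have distinct values. In particular, $\cM$ is big.

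The edges of $\Lambda$ generate a subgroup of $\Z^d$ of index $d!\Vol(\Lambda)$. Choose rational functions whose values represent its cosets. Since $\cM$ is big, some power $\cM^{\otimes b}$ has a non-zero section $s$ such that $sf$ is regular for all the functions $f$ chosen for all the simplices. Multiplying the sections $sf$ by the monomials above, we get $d!\Vol(\Lambda)\binom{k+d}{d}$ sections of $\cM^{\otimes(b+k)}$ with distinct values. These values lie within a distance of $k\Lambda$ that is bounded independently of $k$. Two different simplices thus share $O(k^{d-1})$ values. Hence $h^0(W,\cM^{\otimes(b+k)})\geq\Vol(\Pi)k^d-O(k^{d-1})$, and asymptotic Riemann--Roch concludes.
\end{proof}

\subsection{A maximum problem}\label{parmax}

We look for a divisor that is smaller than $N$, but has larger degrees on the boundary. We find it as Minkowski finds a polytope with prescribed facet areas, by solving an extremal problem. The analogy between Minkowski's theorem and movable curve classes is developed in \cite{LX}. Proposition \ref{fewzeros} is what prevents the solution from degenerating.

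\begin{proof}[Proof of Proposition \ref{polarizations}]
On $X_2$, set $w_i:=N^{n-1}\cdot D_i$. Let $\mathcal{K}$ be the set of $z\in\R_{\geq 0}^r$ such that $N-\sum_iz_iD_i$ is pseudo-effective. It contains $0$ and is closed. It is also bounded, as one sees by computing degrees with respect to a polarization. Proposition \ref{fewzeros} and (\ref{eta}) show that $n\sum_iw_iz_i\leq n\eta N^n<N^n$ on $\mathcal{K}$. We may thus choose $\delta>0$ such that
\begin{equation}\label{linearpart}
n\sum_i(w_i+2\delta)z_i<N^n\quad\textrm{for all }z\in\mathcal{K}.
\end{equation}
Let $z\in\mathcal{K}$ be a point where the continuous function
$$\Phi(z):=\vol\Big(N-\sum_iz_iD_i\Big)+n\sum_i(w_i+2\delta)z_i$$
attains its maximum, and set $L:=N-\sum_iz_iD_i$. Since $\Phi(z)\geq\Phi(0)=N^n$, it follows from (\ref{linearpart}) that $\vol(L)>0$, so $L$ is big. Adding a small $t>0$ to the coordinate $z_i$ therefore yields another point of $\mathcal{K}$. That $\Phi$ does not increase at this point is precisely the inequality (\ref{decrease}). Let $X_3$ and $B$ be given by Proposition \ref{slices}. As $L-B$ is big, so is $N-B$.

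Let $X'\to X_3$ be a smooth projective alteration, and let $\Gamma\subset X'$ be a boundary divisor. If $\Gamma$ dominates some $D_i$, it dominates $D'_i$ with the same degree $b\geq 1$, and
$$N^{n-1}\cdot\Gamma=b\,w_i<b\,(B^{n-1}\cdot D'_i)=B^{n-1}\cdot\Gamma.$$
Otherwise, the image of $\Gamma$ in $X_2$ has dimension $\leq n-2$, so that $N^{n-1}\cdot\Gamma=0\leq B^{n-1}\cdot\Gamma$.

Add a small ample $\Q$-divisor to $B$. Then $B$ becomes ample, all these inequalities become strict, and $N-B$ remains big. Since there are finitely many boundary divisors, these properties persist if we add a sufficiently small ample $\Q$-divisor to $N$, which makes $N$ ample. It remains to multiply $N$ and $B$ by a sufficiently divisible integer.
\end{proof}

\end{document}
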